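\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{conji}{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
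\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cq}{/\!\!/}
\DeclareMathOperator{\per}{\mathbf{per}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coeq}{coeq}
\DeclareMathOperator{\spec}{Spec}

\title{Phantom categories that deform to zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth and proper dg algebra over $\C[c]$ whose fibre at the origin is nonzero and whose other fibres all vanish. We deduce that fullness of an exceptional collection is not preserved by specialisation in smooth projective families, and that it can fail along any prescribed closed subset of an affine base. This disproves the conjecture of Belmans, Okawa and Ricolfi that the nontrivial semiorthogonal decompositions form an open and closed subspace of the moduli space of all semiorthogonal decompositions.
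\end{abstract}

\section{Introduction}

Belmans, Okawa and Ricolfi \cite{BOR} proved that a semiorthogonal decomposition of one fibre of a smooth proper family extends uniquely over an \'etale neighbourhood. Their theorem leaves open whether a nonzero component stays nonzero on the nearby fibres, and they conjectured that it does. We show that it need not. Our first main theorem gives a smooth and proper family of dg categories over the affine line which is concentrated at a single point. Our second realises the same phenomenon with exceptional collections on smooth projective varieties. The ground field is $\C$ throughout.

\subsection{Supports of smooth and proper dg algebras}

Let $T$ be a smooth and proper dg algebra over a commutative ring $S$. Its \textbf{support} is the set of points of $\spec S$ at which the derived fibre of $T$ is nonzero. This set is closed, because $T$ is a perfect complex. If $T$ comes from a smooth and proper $S$-scheme then the support is also open, because smooth morphisms are open. Without properness, openness can fail: the free algebra $\C[c]\langle\xi\rangle$ with $d\xi=c$ is smooth over $\C[c]$ and is supported at the origin. Related vanishing phenomena for curved deformations were studied by Keller, Lowen and Nicol\'as \cite{KLN}. We show that openness can fail for smooth and proper algebras too.

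\begin{thma}[\ref{mainA}]
There is a smooth and proper dg algebra $T$ over $\C[c]$ such that $T[c^{-1}]\simeq 0$ and the fibre of $T$ at $c=0$ is nonzero.
\end{thma}

Localising or completing at the origin gives a nonzero smooth and proper dg algebra over a discrete valuation ring whose generic fibre is zero.

\subsection{Semiorthogonal decompositions in families}

Let $f:X\to U$ be a smooth and proper morphism to an excellent affine scheme. The semiorthogonal decompositions of its fibres, of a fixed length, are parametrised by an algebraic space which is \'etale over $U$ \cite[Theorem A]{BOR}. Call a decomposition of a fibre nontrivial if none of its components is zero.

\begin{conji}[\cite{BOR}, see \S1.4]
The nontrivial decompositions form an open and closed subspace of this algebraic space. In particular, nontriviality of a $U$-linear semiorthogonal decomposition is an open condition on $U$.
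\end{conji}

The question arises whenever one wants to pass indecomposability from a general fibre to a special one, as in \cite{BBOR}. A component which disappears under deformation has no topological $K$-theory, so the difficulty lies with categories such as \textbf{phantoms}: nonzero components whose Grothendieck group and Hochschild homology vanish. Phantoms were first found by Gorchinskiy--Orlov \cite{GO} and B\"ohning--Graf von Bothmer--Katzarkov--Sosna \cite{BGKS}. Krah \cite{Krah} found one on a rational surface, and Liu--Shen \cite{LiuShen} recently found examples in directed dg quivers with three vertices. Matsumoto \cite{Mat} has studied phantoms in families by motivic methods.

\begin{thmb}[\ref{mainB}]
Let $U$ be a connected noetherian affine $\C$-scheme and let $Y\subseteq U$ be a closed subset. There is an iterated projective bundle $X\to U$ and a relative exceptional collection on $X$ whose restriction to the fibre $X_x$ is full if and only if $x\notin Y$. For $x\in Y$, the orthogonal to the collection is a phantom.
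\end{thmb}

Taking $U=\A^1$ and $Y=\{0\}$ disproves the conjecture (\ref{borfalse}). It was known that exceptional collections extend \'etale locally \cite{Hu}, and, by work of Wu reported in \cite[\S1.2]{BOR}, that a decomposition of the general fibre need not specialise. In Theorem B the collection does specialise, and it remains exceptional, but it ceases to generate.

\subsection{The Clifford twist}

The algebra $T$ is patched together over a projective line whose coordinate $u$ has cohomological degree $2$. On each of the two charts we write down a small dg algebra which is smooth over $\C[c]$ and in which $c$ is a coboundary. Over the intersection of the charts, whose ring of functions is $K=\C[u^{\pm1}]$, the two algebras differ by a Clifford algebra $\Cl$ on one odd generator. To correct this we need a nonzero $K$-linear category $\cZ$ which extends to a smooth and proper family across $u=0$, and whose Clifford twist extends to one across $u=\infty$.

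We construct $\cZ$ in \ref{evenodd}. For a certain phantom $\cQ$, it has one semiorthogonal decomposition into copies of $\cQ\otimes K$ and another into copies of $\cQ\otimes\Cl$. Two results go into this. The first embeds one phantom into a category glued from copies of another (\ref{embed}). It is a relative form of Efimov's theorem on the Wall finiteness obstruction for dg categories \cite{Efimov}, in which the building blocks are exceptional objects; our proof uses the mapping torus trick of Mather \cite{Mather}. The second says that two categories with the same semiorthogonal components have a common `finite cover' (\ref{cover}), by analogy with Leighton's theorem on graphs \cite{Leighton}. The only example that we need as input is Krah's.

\subsection{Notation and conventions}

The letter $\kk$ denotes a commutative dg $\C$-algebra. In our applications it is either an ordinary ring or an evenly graded ring with zero differential. Grading is cohomological and modules are right modules. An \textbf{algebra} is a dg $\kk$-algebra. Tensor products, Hom complexes, limits and colimits are derived, and are formed in the appropriate $\infty$-categories. We write $\bD(A)$ for the derived category of $A$, write $\per A$ for its subcategory of compact objects, and put $A^e:=A^{\op}\otimes_\kk A$. If $z$ is a central cocycle and $M$ is a module, then $M/z$ is the cone of $z$ acting on $M$.

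A \textbf{category over $\kk$} is a $\kk$-linear dg category equivalent to some $\per A$. Functors and semiorthogonal decompositions are $\kk$-linear, and tensor products of categories are idempotent completed. We say that $A$, or $\per A$, is \textbf{smooth} if $A$ is perfect over $A^e$, and \textbf{proper} if $A$ is perfect over $\kk$. In a decomposition $\langle\cA_1,\ldots,\cA_r\rangle$ there are no morphisms from $\cA_j$ to $\cA_i$ for $j>i$; we call the $\cA_i$ its \textbf{components}. An object is \textbf{exceptional} if its endomorphism algebra is $\kk$.

\subsection{Structure of the paper}

Section 2 collects the standard facts that we use. Section 3 proves the embedding theorem (\ref{embed}). In Section 4 we construct common covers and the category $\cZ$ (\ref{evenodd}). Section 5 contains the patching argument and the proof of Theorem A, and Section 6 contains the proof of Theorem B.

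\section{Smooth and proper categories}

We recall here the formal properties of localisation and gluing, and then extract from Krah's theorem the two facts about his phantom that we need.

\subsection{Localisation and gluing}

A functor $q:\cE\to\cD$ is a \textbf{localisation} if it identifies $\cD$ with the idempotent completion of the quotient of $\cE$ by a thick subcategory $\cN$. By Neeman's theorem \cite{Neeman}, this happens precisely when restriction along $q$ identifies $\bD(\cD)$ with the right orthogonal to $\cN$ in $\bD(\cE)$. For example, if $z$ is a cocycle of $\kk$ of even degree then $\per A\to\per A[z^{-1}]$ is the localisation killing $A/z$.

\begin{prop}\label{loc}
Let $q:\cE\to\cD$ be a localisation.
\begin{enumerate}
\item An object of $\cD$ is in the essential image of $q$ if and only if its class is in the image of $K_0(\cE)\to K_0(\cD)$.
\item Composites and tensor products of localisations are localisations.
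\item Extension of scalars along $q^{\op}\otimes q$ takes the diagonal bimodule of $\cE$ to that of $\cD$. In particular, if $\cE$ is smooth then so is $\cD$.
\end{enumerate}
\end{prop}
\begin{proof}
The first statement is Thomason's classification of dense subcategories \cite[2.1]{Thomason}. The second follows from the universal property of the quotient; for composites, note that $N\oplus N[1]$ is in the image of $q$ for every $N\in\cD$. The third expresses the fact that restriction along $q$ is fully faithful.
\end{proof}

A category $\langle\cA,\cB\rangle$ is determined by $\cA$, $\cB$ and the bimodule $N$ of morphisms between them, and every bimodule occurs. We call it the \textbf{gluing} along $N$. Gluing commutes with base change. A module over the gluing is a triple $(V_0,V_1,\phi)$, where the $V_i$ are modules over the two components and $\phi:V_0\otimes N\to V_1$ is a module map.

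\begin{prop}\label{glue}\hfill
\begin{enumerate}
\item A bimodule between smooth and proper categories is perfect if and only if it is perfect over $\kk$.
\item A gluing is smooth and proper if and only if both components are smooth and proper and the gluing bimodule is perfect.
\item A functor between smooth and proper categories has both adjoints.
\end{enumerate}
\end{prop}

For these facts see \cite[\S2]{TV}, \cite[\S3]{Orlov} and \cite[\S4]{Perry}; the proofs are formal and apply over any $\kk$. We will use three consequences of (3) for a smooth and proper category $\cE$. A smooth and proper full subcategory of $\cE$ is admissible. A proper localisation of $\cE$ is a component of $\cE$, via its right adjoint. Finally, the components of a decomposition of $\cE$ can be put in any order by mutations \cite{BK}, which do not change their equivalence classes.

\begin{defn}
Let $\cB$ be smooth and proper. A \textbf{$\cB$-tower} is a smooth and proper category with a decomposition into $n\geq1$ components, each equivalent to $\cB$.
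\end{defn}

Thus a $(\per\kk)$-tower is a proper category with a full exceptional collection.

\subsection{Krah's phantom}

\begin{thm}[\cite{Krah}, 1.1]\label{krah}
For a suitably general choice of ten points in $\PP^2_\C$, their blowup $\Sigma$ has an exceptional collection of $13$ line bundles which is not full.
\end{thm}

Let $\cP\neq0$ be the orthogonal to this collection. The surface $\Sigma$ also has a full exceptional collection of length $13$, by the blowup formula \cite{OrlovBl}. If $\cC$ is a category over $\kk$, we write $\cP\otimes\cC$ for the tensor product over $\C$, regarded as a category over $\kk$. It is nonzero if $\cC$ is, and it is smooth and proper if $\cC$ is.

\begin{lem}\label{universal}
Let $\cC$ be a category over $\kk$.
\begin{enumerate}
\item The category $\per\Sigma\otimes\cC$ has a decomposition into $13$ copies of $\cC$, and another into $13$ copies of $\cC$ and one copy of $\cP\otimes\cC$.
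\item The group $K_0(\cP\otimes\cC)$ vanishes, as does the Hochschild homology of $\cP\otimes\cC$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), tensor the two decompositions of $\per\Sigma$ with $\cC$. For (2), the full collection shows that $K_0((\per\Sigma)^{\op}\otimes\per\Sigma)\cong\Z^{169}$. The other collection exhibits $\Z^{169}\oplus K_0(\cP^{\op}\otimes\cP)$ as a summand of this group. Hence $K_0(\cP^{\op}\otimes\cP)=0$. Perfect $\cP$-bimodules act on $\cP\otimes\cC$ by exact functors, and the induced maps on $K_0$ and on Hochschild homology are additive in triangles of bimodules. The diagonal has class zero and acts as the identity.
\end{proof}

\section{An embedding theorem}

The aim of this section is to embed one smooth and proper category into a tower built from another (\ref{embed}). We first describe an operation on algebras which includes cell attachments and coequalisers. We then show that it preserves the property of being a localisation of a tower, subject to a condition in $K_0$.

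\subsection{Coning off a bimodule map}

\begin{defn}
Let $D$ be an algebra and $m:M\to D$ a map of $D$-bimodules. Let $T_D(M)$ be the tensor algebra. We write $D\cq m$ for the pushout of algebras $D\leftarrow T_D(M)\to D$, where the first map is induced by $m$ and the second by the zero map.
\end{defn}

A map $D\cq m\to Y$ is therefore an algebra map $\alpha:D\to Y$ together with a nullhomotopy of the bimodule map $\alpha m$. When $M$ is a shift of $D^e$, this is the usual attachment of a free variable killing a cocycle; we call it a \textbf{cell attachment}. Let $\Omega_D$ be the fibre of the multiplication $D\otimes D\to D$.

\begin{lem}\label{cones}\hfill
\begin{enumerate}
\item If $F=T_D(L)$, then $D\simeq F\cq m$ for the natural map $m:F\otimes_DL\otimes_DF\to F$.
\item Let $\varphi,\psi:D\to D$ be algebra maps. Then $\coeq(\varphi,\psi)\simeq D\cq m$, where the source of $m$ is the extension of scalars of $\Omega_D$ along $\varphi\otimes\psi:D^e\to D^e$.
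\item One has $\coeq(\id_D,\id_D)\simeq T_D(\Omega_D[1])$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), a map $F\cq m\to Y$ consists of an algebra map $D\to Y$, a bimodule map $L\to Y$, and a nullhomotopy of the latter. The last two pieces of data form a contractible space.

For (2), fix $\alpha:D\to Y$. The functor taking an algebra to its $\kk$-linear module category, pointed by the free module, is fully faithful \cite[4.8.5.11]{HA}. So a homotopy between $\alpha\varphi$ and $\alpha\psi$ is a natural transformation between the two induction functors whose value on the free module is identified with the identity. Equivalently, it is a factorisation of the bimodule map
$$D\otimes D\longrightarrow {}_{\alpha\varphi}Y_{\alpha\psi},\qquad a\otimes b\mapsto\alpha\varphi(a)\,\alpha\psi(b)$$
through the multiplication $D\otimes D\to D$. This is the same as a nullhomotopy of its restriction to $\Omega_D$. We may thus take $m$ to be adjoint to $\Omega_D\to D\otimes D\to{}_\varphi D_\psi$.

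If $\varphi=\psi=\id$ then this map $m$ is null. A nullhomotopy of $\alpha m$ is then a bimodule map $\Omega_D[1]\to Y$, which proves (3).
\end{proof}

\subsection{Localisations of towers}

Fix a smooth and proper category $\cB$.

\begin{defn}
An algebra $D$ is \textbf{$\cB$-presented} if there is a $\cB$-tower $\cE$ and a localisation $\cE\to\per D$ whose essential image contains $D$. A $D$-bimodule is \textbf{of free class} if it is perfect and its class in $K_0(D^e)$ is an integer multiple of $[D^e]$. An algebra is of free class if its diagonal bimodule is.
\end{defn}

Bimodules of free class are preserved by shifts, cones, and extension of scalars along algebra maps $D^e\to D'^e$.

\begin{prop}\label{presented}
If $D$ is $\cB$-presented and $m:M\to D$ is a bimodule map with $M$ of free class, then $D\cq m$ is $\cB$-presented.
\end{prop}
\begin{proof}
Put $N:=\cone(m)$, with its natural map $s:D\to N$. Let $\cG$ be the gluing of two copies of $\per D$ along $N$. We construct localisations from a $\cB$-tower to $\cG$ and from $\cG$ to $\per(D\cq m)$.

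Let $q:\cE\to\per D$ be the given localisation, with kernel $\cN$. The image of $q^{\op}\otimes q$ contains the bimodule $D^e$ by hypothesis, and contains the diagonal by \ref{loc}(3). By \ref{loc}(1) it therefore contains $N$. Choose a perfect $\cE$-bimodule $\tilde N$ mapping to $N$, and let $\tilde\cG$ be the gluing of two copies of $\cE$ along $\tilde N$. This is a $\cB$-tower. A $\tilde\cG$-module $(V_0,V_1,\phi)$ is right orthogonal to both copies of $\cN$ exactly when $V_0$ and $V_1$ are $D$-modules. In that case a map $V_0\otimes_\cE\tilde N\to V_1$ is the same as a map $V_0\otimes_DN\to V_1$. Hence $\cG$ is a localisation of $\tilde\cG$.

The element $s(1)$ defines a morphism between the two copies of the free module $D$ in $\cG$. A module $(V_0,V_1,\phi)$ is right orthogonal to its cone exactly when the composite
$$V_0\xrightarrow{1\otimes s}V_0\otimes_DN\xrightarrow{\phi}V_1$$
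is an equivalence. Such a triple amounts to a $D$-module $V$ with a retraction of $V\to V\otimes_DN$. Equivalently, it is a $D$-module $V$ with a nullhomotopy of $1\otimes m:V\otimes_DM\to V$. This is precisely a module over $D\cq m$, since a $T_D(M)$-module is a $D$-module $V$ with a map $V\otimes_DM\to V$, and pushouts of algebras give pullbacks of module categories. So $\per(D\cq m)$ is a localisation of $\cG$. Either copy of $D$ maps to the free module, because it corepresents the forgetful functor.
\end{proof}

\subsection{The mapping torus argument}

\begin{thm}\label{embed}
Let $E\to C$ be a map between smooth and proper algebras, both of free class. Then $\per C$ is a component of a $(\per E)$-tower.
\end{thm}
\begin{proof}
Put $\cB:=\per E$. Since $C$ is proper, it is enough to show that $C$ is $\cB$-presented.

Write $C$ as a filtered colimit of algebras obtained from $E$ by finitely many cell attachments. A smooth and proper algebra is a compact object of the $\infty$-category of algebras (\cite[2.13]{TV}, and \cite[7.3.5.8]{HA} for general $\kk$). So there is one such algebra $D$, and algebra maps $i:C\to D$ and $r:D\to C$, with $ri\simeq\id_C$.

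The algebra $E$ is $\cB$-presented, and hence so is $D$ by \ref{presented}. Moreover $D$ is of free class. Indeed, if $D''$ is obtained from $D'$ by a cell attachment, then the fibre of $D''\otimes_{D'}D''\to D''$ is a shift of the free bimodule. Thus $\Omega_D$ is of free class, and \ref{cones}(2) and \ref{presented} show that
$$F:=\coeq(ir,\id_D)$$
is $\cB$-presented.

For an algebra $Y$, consider the space of pairs of maps $\alpha:D\to Y$ and $\beta:C\to Y$ equipped with homotopies $\alpha\simeq\beta r$ and $\beta\simeq\alpha i$. Eliminating $\beta$ identifies it with the space of maps $F\to Y$. Eliminating $\alpha$ identifies it with the space of maps $\coeq(ri,\id_C)\to Y$. By \ref{cones}(3) we obtain
$$F\simeq\coeq(\id_C,\id_C)\simeq T_C(\Omega_C[1]).$$
The bimodule $\Omega_C[1]$ is of free class because $C$ is. Now \ref{cones}(1) and \ref{presented} show that $C$ is $\cB$-presented.
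\end{proof}

\begin{rmk}
When $E=\kk$ is a field, \ref{embed} is due to Efimov \cite{Efimov}. We will also need the case in which $\per E$ is itself a phantom.
\end{rmk}

\section{Even and odd decompositions}

This section compares different decompositions of the same category. Up to taking multiples, the resulting relation between lists of components turns out to be transitive (\ref{congruence}). Together with the embedding theorem, this produces the category $\cZ$ by a short calculation.

\subsection{Common covers}

We use the following description of a quotient category. If $e$ is an idempotent of an algebra $\Gamma$, the endomorphism algebra of $\Gamma$ in the quotient of $\per\Gamma$ by $e\Gamma$ is the derived quotient $\Gamma/^{\mathbb L}\Gamma e\Gamma$ of \cite[\S9]{BCL}. It sits in a triangle of bimodules
\begin{equation}\label{triangle}
\Gamma e\otimes_{e\Gamma e}e\Gamma\longrightarrow\Gamma\longrightarrow\Gamma/^{\mathbb L}\Gamma e\Gamma\longrightarrow.
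\end{equation}
One reads this off from Drinfeld's model of the quotient \cite[\S3]{Drinfeld}, as in \cite[\S4.2]{Booth}.

\begin{prop}\label{cover}
Let $\cD$ and $\cD'$ be smooth and proper categories. Suppose that each has a decomposition whose components are equivalent, in some order, to $\cA_1,\ldots,\cA_r$. Then there is a smooth and proper category which has a decomposition into $r$ copies of $\cD$ and a decomposition into $r$ copies of $\cD'$.
\end{prop}
\begin{proof}
After mutating, we may assume that the components appear in the same order. Write $\cA_i=\per A_i$ with $A_i$ cofibrant. Then $\cD$ and $\cD'$ are the perfect modules over dg categories $\Lambda$ and $\Lambda'$ with objects $1,\ldots,r$, such that
$$\Lambda(i,i)=\Lambda'(i,i)=A_i,\qquad \Lambda(i,j)=\Lambda'(i,j)=0\quad(i>j).$$
We take all of the Hom complexes to be cofibrant over $\kk$.

Define a dg category $\Gamma$ with objects $(i,z)$, for $1\leq i\leq r$ and $z\in\Z/r$. The endomorphism algebra of $(i,z)$ is $A_i$. For $i<j$ put
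$$\Gamma\big((i,z),(j,z)\big):=\Lambda(i,j),\qquad \Gamma\big((i,z),(j,z+j-i)\big):=\Lambda'(i,j).$$
The two targets are distinct because $0<j-i<r$. All other Hom complexes are zero. Composition is inherited from $\Lambda$ and $\Lambda'$, and the composite of an off-diagonal morphism of $\Lambda$ with one of $\Lambda'$, in either order, is zero. We regard $\Gamma$ as an algebra with one idempotent for each object. By \ref{glue}, $\per\Gamma$ is smooth and proper, and so is the thick subcategory generated by any set of objects of $\Gamma$.

Call the set of objects with a fixed value of $z$ a \textbf{row}. The full subcategory on a row is $\Lambda$. Consider a chain of objects in which every step has a nonzero Hom complex. The total change in $z$ is the sum of the numbers $j-i$ over the off-diagonal steps coming from $\Lambda'$. This sum is an integer between $0$ and $r-1$, and it is positive if there is any such step. So a chain which leaves a row never returns to it.

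Order the rows arbitrarily, and let $\cG_t$ be the thick subcategory generated by the first $t$ of them. Let $f$ be the idempotent of the $t$-th row and $e$ the sum of the idempotents of the earlier rows. Compute $f\Gamma e\otimes_{e\Gamma e}e\Gamma f$ using the bar complex relative to the object idempotents. Its terms are indexed by chains which leave the $t$-th row and return to it, so it is zero. By \eqref{triangle}, the endomorphism algebra of $f\Gamma$ in $\cG_t/\cG_{t-1}$ is $f\Gamma f=\Lambda$. The $\cG_t$ are admissible, so we obtain a decomposition of $\per\Gamma$ into $r$ copies of $\cD$.

The change of variable $z\mapsto i-z$ interchanges the roles of $\Lambda$ and $\Lambda'$, and gives the second decomposition.
\end{proof}

\subsection{Absorption}

The \textbf{type} of a decomposition is the formal sum of its components. It is an element of the free commutative monoid on the equivalence classes of smooth and proper categories over $\kk$.

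\begin{defn}
Write $\mathbf a\sim\mathbf b$ if some smooth and proper category has a decomposition of type $\mathbf a$ and a decomposition of type $\mathbf b$. Write $\mathbf a\approx\mathbf b$ if $n\mathbf a\sim n\mathbf b$ for some $n\geq1$.
\end{defn}

\begin{lem}\label{congruence}
The relation $\approx$ is an equivalence relation compatible with addition.
\end{lem}
\begin{proof}
Symmetry is clear. Taking products of categories shows that $\sim$ is reflexive and that relations $\sim$ can be added. Passing to common multiples gives the same for $\approx$. For transitivity we may likewise assume that $\mathbf a\sim\mathbf b$ via $\cD$ and that $\mathbf b\sim\mathbf c$ via $\cD'$. Apply \ref{cover} to the two decompositions of type $\mathbf b$. Refining the copies of $\cD$ and of $\cD'$ gives $r\mathbf a\sim r\mathbf c$.
\end{proof}

From now on $K:=\C[u^{\pm1}]$, where $|u|=2$, and $\eta:=u^{-1}$. Every dg $K$-module is quasi-isomorphic to a sum of shifts of $K$.

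\begin{prop}\label{absorb}
Suppose either that $\cB=\per\kk$, or that $\kk=K$ and $\cB=\cP\otimes\cB'$ for some nonzero smooth and proper $\cB'$. Let $\cC$ be smooth and proper over $\kk$. Then there is an $a\geq1$ such that
$$a\cB+\cP\otimes\cP\otimes\cC\ \approx\ a\cB.$$
\end{prop}
\begin{proof}
Put $\cA:=\cP\otimes\cC$ and write $\cA=\per C'$. In the first case put $E:=\kk$ and $C:=C'$. In the second case write $\cB=\per E$ and put $C:=C'\otimes_K\End_K(E)$. The regular representation gives a map $E\to C$, and $\per C\simeq\cA$ because $E$ is a nonzero finite sum of shifts of $K$. By \ref{universal}(2) we have $K_0(C^e)=0$, and in the second case also $K_0(E^e)=0$. So in both cases \ref{embed} applies. It gives a relation $\cA+\cS\sim n\cB$ for some $\cS$ and some $n\geq1$.

By \ref{universal}(1) we have $13\cA+\cP\otimes\cA\sim13\cA$. Therefore
$$13n\cB+\cP\otimes\cA\ \approx\ 13\cA+13\cS+\cP\otimes\cA\ \approx\ 13\cA+13\cS\ \approx\ 13n\cB.\qedhere$$
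\end{proof}

\subsection{The Clifford twist}

Let $\Cl$ be the graded $K$-algebra $K\langle\xi\rangle/(\xi^2-\eta)$, where $|\xi|=-1$. It is free over $K$ on $1$ and $\xi$. As $2$ is invertible, left and right multiplication give an isomorphism of graded algebras
\begin{equation}\label{azumaya}
\Cl\otimes_K\Cl^{\op}\cong\End_K(\Cl),
\end{equation}
where we use the Koszul sign rule. In particular $\Cl$ is smooth and proper over $K$. Put $\cQ:=\cP\otimes\cP$, and define categories over $K$ by
$$\cQ_{\mathrm{ev}}:=\cQ\otimes\per K,\qquad\cQ_{\mathrm{odd}}:=\cQ\otimes\per\Cl.$$

\begin{thm}\label{evenodd}
There is a category $\cZ$ over $K$ which is both a $\cQ_{\mathrm{ev}}$-tower and a $\cQ_{\mathrm{odd}}$-tower.
\end{thm}
\begin{proof}
Two applications of \ref{absorb} give $a,b\geq1$ with
$$a\cQ_{\mathrm{ev}}+\cQ_{\mathrm{odd}}\approx a\cQ_{\mathrm{ev}},\qquad b\cQ_{\mathrm{odd}}+\cQ_{\mathrm{ev}}\approx b\cQ_{\mathrm{odd}}.$$
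Using the first relation $b$ times and the second $a$ times, we get
$$a\cQ_{\mathrm{ev}}\ \approx\ a\cQ_{\mathrm{ev}}+b\cQ_{\mathrm{odd}}\ \approx\ b\cQ_{\mathrm{odd}}.\qedhere$$
\end{proof}

\begin{cor}\label{models}
There are nonzero algebras $Z_0$ and $Z_\infty$, smooth and proper over $\C[u]$ and $\C[\eta]$ respectively, such that $Z_\infty[\eta^{-1}]$ is Morita equivalent over $K$ to $Z_0[u^{-1}]\otimes_K\Cl^{\op}$.
\end{cor}
\begin{proof}
Let $S$ be $\C[u]$ or $\C[\eta]$. We claim that every $\cQ_{\mathrm{ev}}$-tower is the base change of a smooth and proper category over $S$. The category $\cQ_{\mathrm{ev}}$ itself has the model $\cQ\otimes\per S$. Inductively, consider a tower $\langle\cE,\cQ_{\mathrm{ev}}\rangle$ where $\cE$ has a model $\cE_S$. The gluing bimodule is an object of $\cE\otimes\cQ^{\op}$. This category is a localisation of $\cE_S\otimes\cQ^{\op}$, and its Grothendieck group vanishes by \ref{universal}(2). So the bimodule lifts by \ref{loc}(1), and gluing along a lift proves the claim.

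Let $\cZ$ be as in \ref{evenodd}. Since it is a $\cQ_{\mathrm{odd}}$-tower, \eqref{azumaya} shows that $\cZ\otimes_K\per\Cl^{\op}$ is a $\cQ_{\mathrm{ev}}$-tower. Take $\per Z_0$ to be a model of $\cZ$ over $\C[u]$, and $\per Z_\infty$ to be a model of $\cZ\otimes_K\per\Cl^{\op}$ over $\C[\eta]$.
\end{proof}

\section{A family supported at one point}

Put $R:=\C[c]$, with $c$ in degree zero. We describe two local models which are smooth over $R$ and vanish away from the origin. After proving a general patching statement (\ref{patch}), we combine them with the algebras of \ref{models} to obtain Theorem A.

\subsection{Two local models}

Let $B_\infty$ be the free algebra $R\langle\xi\rangle$ with $|\xi|=-1$ and $d\xi=2c$. The element $\eta:=\xi^2$ is a central cocycle, so $B_\infty$ is an algebra over $R[\eta]$. As a complex it is the cone of $2c$ acting on $R[\eta]$.

Let $V\subseteq R\otimes\Cl$ be the graded $R[u]$-module with basis $1,\xi$. Left multiplication by $c\xi^{-1}$ preserves $V$, and defines an endomorphism $\delta$ of degree one:
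$$\delta(1)=cu\,\xi,\qquad\delta(\xi)=c,\qquad\delta^2=c^2u.$$
Let $B_0$ be the graded matrix algebra of $R[u]$-linear endomorphisms of $V$, with differential the graded commutator $[\delta,-]$. This squares to zero because $\delta^2$ is central.

\begin{prop}\label{local}\hfill
\begin{enumerate}
\item The algebras $B_0$ and $B_\infty$ are proper over $R[u]$ and $R[\eta]$ respectively.
\item The element $c$ is a coboundary in both algebras.
\item There is an isomorphism $B_0[u^{-1}]\cong B_\infty[\eta^{-1}]\otimes_K\Cl^{\op}$ of algebras over $R\otimes K$.
\item Both algebras are smooth over $R$.
\end{enumerate}
\end{prop}
\begin{proof}
Both algebras have finitely generated cohomology over graded polynomial rings, which gives (1). For (2), we have $c=d(\xi/2)$ in $B_\infty$. In $B_0$ we have $c=[\delta,b]$, where $b(1)=\xi$ and $b(\xi)=0$. For (3), note that $B_\infty[\eta^{-1}]$ is $R\otimes\Cl$ with differential $[c\xi^{-1},-]$, because $[c\xi^{-1},\xi]=2c$. Now apply \eqref{azumaya}.

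The algebra $B_\infty$ is obtained from $R$ by one cell attachment, so it is smooth. It remains to treat $B_0$. Enveloping algebras will be formed over $R$. The fibre $B_0/c$ is a graded matrix algebra over $\C[u]$ with zero differential, so it is smooth over $\C$. It is thus perfect over $B_0^e/c$, and hence over $B_0^e$. It follows that $B_0/c^2$ is a perfect bimodule. We show that $c^2$ acts as zero on the diagonal bimodule. Then $B_0$ is a summand of $B_0/c^2$, and is perfect as required.

Let $\partial$ be the $R$-linear derivation of the graded algebra $B_0$ given by differentiating matrix entries with respect to $u$. Then
$$d(\partial\delta)=[\delta,\partial\delta]=\partial(\delta^2)=c^2,\qquad d\partial-\partial d=-[\partial\delta,-].$$
Regard $\partial\delta$ and $\partial$ as Hochschild cochains of $B_0$ over $R$, of arities $0$ and $1$. Both have total degree $-1$. Consider the Hochschild differential of $\partial\delta\pm\partial$. Its component of arity $2$ vanishes because $\partial$ is a derivation. With the appropriate choice of sign, its component of arity $1$ vanishes by the second identity. Its component of arity $0$ is $c^2$ by the first. So $c^2=0$ in $H^0\Hom_{B_0^e}(B_0,B_0)$.
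\end{proof}

\begin{rmk}
Up to signs, $B_\infty$ and $B_0$ correspond to matrix factorisations of the potentials $\eta x^2+2cx$ and $c^2u$. Completing the square gives $\eta x^2+2cx=\eta(x+cu)^2-c^2u$, and the leftover square accounts for the Clifford algebra in (3), as in Kn\"orrer periodicity \cite{Knorrer}. Neither potential has a critical point when $c\neq0$. We do not use this description.
\end{rmk}

\begin{lem}\label{smoothtensor}
Let $S$ be $\C[u]$ or $\C[\eta]$. Let $Z$ be a smooth algebra over $S$, and let $B$ be an algebra over $R\otimes S$ which is smooth over $R$. Then $A:=Z\otimes_SB$ is smooth over $R$.
\end{lem}
\begin{proof}
The bimodule $Z$ lies in the thick subcategory generated by $Z\otimes_SZ$. Tensoring over $S$ with $B$, we see that the bimodule $A$ lies in the thick subcategory generated by $Z\otimes_SZ\otimes_SB\simeq A\otimes_BA$. The latter is induced from the perfect $B^{\op}\otimes_RB$-module $B$, so it is perfect over $A^{\op}\otimes_RA$.
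\end{proof}

\subsection{Patching}

The construction of a generator in the next proof follows Bondal--Van den Bergh \cite[\S3]{BVdB}.

\begin{prop}\label{patch}
Let $A_0$ and $A_\infty$ be proper algebras over $R[u]$ and $R[\eta]$ respectively, both smooth over $R$. Suppose given an $(R\otimes K)$-linear Morita equivalence between $A_{01}:=A_0[u^{-1}]$ and $A_\infty[\eta^{-1}]$. Then
$$\cT:=\per A_0\times_{\per A_{01}}\per A_\infty$$
is equivalent to $\per T$ for a smooth and proper algebra $T$ over $R$. The projections to $\per A_0$ and $\per A_\infty$ are localisations.
\end{prop}
\begin{proof}
Put $\bT:=\bD(A_0)\times_{\bD(A_{01})}\bD(A_\infty)$. Coproducts in $\bT$ are computed componentwise, and for $X,Y\in\bT$ there is a triangle
\begin{equation}\label{MV}
\Hom(X,Y)\longrightarrow\Hom(X_0,Y_0)\oplus\Hom(X_\infty,Y_\infty)\longrightarrow\Hom(X_{01},Y_{01})\longrightarrow.
\end{equation}
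In particular the objects of $\cT$ are compact in $\bT$.

\emph{Generation.} By \ref{loc}(1), there is an object $G\in\cT$ with $G_0=A_0\oplus A_0[1]$. Put $G':=(0,A_\infty/\eta)$. If $\Hom(G',Y)=0$ then $\eta$ acts invertibly on $Y_\infty$, and \eqref{MV} gives $\Hom(X,Y)\simeq\Hom(X_0,Y_0)$ for every $X$. If also $\Hom(G,Y)=0$, then $Y_0=0$ and hence $Y=0$. So $G\oplus G'$ is a compact generator. With $T:=\End(G\oplus G')$ we get $\bT\simeq\bD(T)$ and $\cT\simeq\per T$. We have also identified the right orthogonal to $G'$ with $\bD(A_0)$, so the first projection is a localisation. The same holds for the second, by symmetry.

\emph{Properness.} Let $X,Y\in\cT$, and denote the last three Hom complexes in \eqref{MV} by $M_0$, $M_\infty$ and $M_{01}$. Thus $M_0[u^{-1}]\simeq M_{01}\simeq M_\infty[\eta^{-1}]$. The graded $R[u]$-module $H^*(M_0)$ is finitely generated. Hence $H^n(M_0)$ is finitely generated over $R$, vanishes for $n\ll0$, and maps isomorphically to $H^n(M_{01})$ for $n\gg0$. Similarly $H^n(M_\infty)$ is finitely generated over $R$, vanishes for $n\gg0$, and maps isomorphically to $H^n(M_{01})$ for $n\ll0$. By periodicity every $H^n(M_{01})$ is finitely generated as well. So $\Hom(X,Y)$ has bounded and finitely generated cohomology, and it is perfect because $R$ is regular.

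\emph{Smoothness.} For any $R$-algebra $B$, tensoring with $\bD(B)$ amounts to taking $B$-module objects, and so preserves fibre products. It follows as above that an object of $\bT\otimes_R\bD(B)$ is compact if its restrictions to both charts are compact. The same applies to the opposite algebras, which patch to $\cT^{\op}$. It is therefore enough to check that the diagonal of $T$ becomes perfect over each of the four algebras $A_i^{\op}\otimes_RA_j$, where $i,j\in\{0,\infty\}$.

For $i=j$ we obtain the diagonal of $A_i$, by \ref{loc}(3), and this is perfect by hypothesis. For $(i,j)=(0,\infty)$ we obtain the kernel of the functor $\bD(A_0)\to\bT\to\bD(A_\infty)$, in which the first map is right adjoint to the projection. This kernel is the bimodule $W$ defining the given Morita equivalence, regarded as a module over
$$\Pi:=A_0^{\op}\otimes_RA_\infty.$$
The algebra $A_{01}$ is smooth over $R$ by \ref{loc}(3), and the Morita equivalence takes its diagonal to $W$. So $W$ is perfect over $\Pi[u^{-1},\eta^{-1}]$. Let $w:=u\otimes\eta-1\in\Pi$. Both $u$ and $\eta$ act invertibly on $\Pi/w$, so $\Pi[u^{-1},\eta^{-1}]/w\simeq\Pi/w$ is perfect over $\Pi$. Hence $W/w$ is perfect over $\Pi$. Since the equivalence is $K$-linear, $w$ acts as zero on $W$. Thus $W$ is a summand of $W/w$, and is perfect. The case $(\infty,0)$ is symmetric.
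\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{mainA}
There is a smooth and proper algebra $T$ over $\C[c]$ such that $T[c^{-1}]\simeq0$ and $T/c\not\simeq0$.
\end{thm}
\begin{proof}
Take $Z_0$ and $Z_\infty$ from \ref{models}, and put
$$A_0:=Z_0\otimes_{\C[u]}B_0,\qquad A_\infty:=Z_\infty\otimes_{\C[\eta]}B_\infty.$$
By \ref{local} and \ref{smoothtensor}, these are smooth over $R$, and proper over $R[u]$ and $R[\eta]$ respectively. By \ref{local}(3) we have
$$A_0[u^{-1}]\simeq Z_0[u^{-1}]\otimes_K\Cl^{\op}\otimes_KB_\infty[\eta^{-1}],$$
which by \ref{models} is Morita equivalent over $R\otimes K$ to $A_\infty[\eta^{-1}]$. So \ref{patch} produces a smooth and proper algebra $T$ over $R$.

By \ref{local}(2), both $A_0[c^{-1}]$ and $A_\infty[c^{-1}]$ are zero. The triangle \eqref{MV} then gives $T[c^{-1}]\simeq0$. On the other hand $B_\infty\simeq\C[\eta]$ as a $\C[\eta]$-module, so $A_\infty\simeq Z_\infty\not\simeq0$ as complexes. As $\per A_\infty$ is a localisation of $\per T$, the algebra $T$ is nonzero. If $T/c$ were zero then $T$ would be quasi-isomorphic to $T[c^{-1}]$, a contradiction.
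\end{proof}

\begin{cor}\label{anysupport}
Let $S$ be a noetherian commutative $\C$-algebra. Every closed subset of $\spec S$ is the support of a smooth and proper algebra over $S$.
\end{cor}
\begin{proof}
Let the subset be cut out by $f_1,\ldots,f_n$. Let $T_i$ be the base change of $T$ along the map $\C[c]\to S$ sending $c$ to $f_i$. Its support is the zero locus of $f_i$. Over a field, a tensor product of nonzero complexes is nonzero, so $T_1\otimes_S\cdots\otimes_ST_n$ has the required support.
\end{proof}

\section{Families of projective varieties}

We now pass from dg algebras to varieties. In this section $U=\spec S$ is a connected noetherian affine $\C$-scheme, and exceptional collections are taken relative to $S$.

\subsection{Geometric realisation}

Over a field, the following result is due to Orlov \cite[\S5]{Orlov}. We give a proof over $S$ along the same lines.

\begin{prop}\label{realise}
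Let $\cE$ be a proper category over $S$ with a full exceptional collection. There is an iterated projective bundle $X\to U$, and a full exceptional collection of line bundles on $X$ containing $\cO_X$, such that some subcollection generates a category equivalent to $\cE$.
\end{prop}
\begin{proof}
We induct on the length of the collection, taking $X=U$ for length one. Write $\cE=\langle\cE',E\rangle$ with $E$ exceptional, and realise $\cE'$ on $X'$. The gluing module $\Hom(-,E)$ on $\cE'$ is represented by an object $M\in\cE'\subseteq\per X'$. As $X'$ is projective over $S$, we may take $M$ to be a complex of vector bundles in degrees $a,\ldots,b$.

Choose $r\geq\max(1,b-a)$, and let $p:X'\times\PP^r\to X'$ be the projection. Let $J$ be the exact Koszul complex on $\PP^r$, in degrees $-r-1,\ldots,0$. Thus $J^0=\cO$, and $J^{-i}$ is a sum of copies of $\cO(-i)$. The total complex $L:=M\boxtimes J$ is a bounded exact complex of vector bundles. So $N':=\ker(L^a\to L^{a+1})$ is a vector bundle, and $N'[-a]$ is quasi-isomorphic to the brutal truncation $L^{\geq a}$. This truncation contains $M\boxtimes J^0$ as a subcomplex. The quotient has terms $M^j\boxtimes J^{-i}$ with $1\leq i\leq r$, all of which have zero derived pushforward. Hence $p_*N'\simeq M[a]$. The bundle $N:=N'\oplus\cO(-1)^{\oplus2}$ has the same pushforward and has rank at least two.

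Let $\pi:X\to X'\times\PP^r$ be the projective bundle with $\pi_*\cO_\pi(1)=N$. By the projective bundle formula \cite{OrlovBl}, $X$ has a full exceptional collection of line bundles containing the pullback of the collection on $X'$, followed later by $\cO_\pi(1)$. For $F\in\cE'$ we have, naturally in $F$,
$$\Hom(\pi^*p^*F,\cO_\pi(1))\simeq\Hom(F,M[a]).$$
So $\langle\pi^*p^*\cE',\cO_\pi(1)[-a]\rangle$ and $\cE$ are gluings along the same module, and are equivalent.
\end{proof}

\subsection{Failure of fullness}

\begin{thm}\label{mainB}
Let $Y\subseteq U$ be a closed subset. There is an iterated projective bundle $X\to U$ and a decomposition
$$\per X=\langle\cW,F_1,\ldots,F_n\rangle,$$
with $n\geq1$ and the $F_i$ exceptional, such that the fibre $\cW_x$ is zero for $x\notin Y$ and is a phantom for $x\in Y$. In particular, the restriction of $F_1,\ldots,F_n$ to $X_x$ is an exceptional collection for every $x$, and it is full if and only if $x\notin Y$.
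\end{thm}
\begin{proof}
By \ref{anysupport} there is a smooth and proper category $\cC$ over $S$ with support $Y$. Put $\cV:=\cP\otimes\cP\otimes\cC$, which has the same support. Apply \ref{absorb} with $\kk=S$ and $\cB=\per S$. We obtain a category $\cE$ which has a full exceptional collection, and which also has a decomposition into a positive number of exceptional objects and a positive number of copies of $\cV$.

Realise $\cE$ on $X$ using \ref{realise}. After mutating, $\per X$ decomposes into $\cE$ and some exceptional objects. Refine this by the second decomposition of $\cE$, and mutate again to collect the copies of $\cV$ on the left. This gives a decomposition of the stated form in which $\cW$ is a $\cV$-tower.

Base change to a point $x$ gives a decomposition of $\per X_x$ into exceptional objects and the $\cV_x$-tower $\cW_x$. The latter is nonzero exactly when $x\in Y$. Its Grothendieck group and Hochschild homology vanish by \ref{universal}(2).
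\end{proof}

\begin{cor}\label{borfalse}
There is a smooth projective family over $\A^1_\C$ for which the nontrivial semiorthogonal decompositions of length two do not form an open subspace of the moduli space of \cite{BOR}.
\end{cor}
\begin{proof}
Take $U=\A^1$ and $Y=\{0\}$ in \ref{mainB}. The decomposition $\langle\cW,\langle F_1,\ldots,F_n\rangle\rangle$ defines a section of the moduli space over $\A^1$. The set of points at which it is nontrivial is $\{0\}$, which is not open.
\end{proof}

\end{document}
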